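\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Rigidity of expanders and Ramanujan graphs at Maxwell's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A large $k$-regular graph has enough edges to be rigid in $\R^d$ only when $k\geq 2d$. We prove that, for every $d\geq 2$, this condition is also sufficient for expanders of large girth and for all but finitely many $k$-regular Ramanujan graphs. These graphs are even globally rigid. The same method gives a Maxwell-Laman characterization of minimal rigidity, in all dimensions, for a class of expanders of large girth, and a linear time rigidity test within this class.
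\end{abstract}

\section{Introduction}

This paper concerns generic bar-and-joint frameworks in $\R^d$ whose graphs are expanders with few short cycles. We show that they become rigid as soon as the number of bars allows it. In particular, for each $k$ and each $d\geq2$, we determine up to finitely many exceptions which $k$-regular Ramanujan graphs are rigid in $\R^d$.

\head{Maxwell's count.}
A rigid graph on $n>d$ vertices has at least $dn-\binom{d+1}{2}$ edges \cite{maxwell}. In the plane, this count and its analogue for subgraphs characterize minimal rigidity \cite{laman}. For $d\geq3$ they do not. General sufficient conditions ask for many more edges: Vill\'anyi's theorem \cite{villanyi}, for instance, assumes $d(d+1)$-connectivity, whereas the count only requires average degree about $2d$.

\head{Ramanujan graphs.}
A connected $k$-regular graph is {\em Ramanujan} if its adjacency eigenvalues other than $\pm k$ have absolute value at most $2\sqrt{k-1}$. The question of their rigidity goes back to Servatius \cite{servatius}. In the plane, global rigidity is known for $k\geq8$, for large graphs with $k=6,7$, and for large vertex-transitive graphs with $k=4,5$ \cite{cdg,cdgg}. The hardest case is $k=2d$. There the number of bars exceeds the minimum by only $\binom{d+1}{2}$, however large the graph is.

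\head{Liftings and loop breaking.}
Borcea, Streinu and Tanigawa \cite{bst} showed that the rigidity of periodic body-and-bar frameworks is decided by a matroid union on the quotient graph, provided that one may choose how the edges are lifted. They replace edges by loops, for which the rank is easy to find, and then {\em break} the loops by a limit argument.

Our argument has analogous steps for a finite graph, where no choice of lifting seems available. The observation is that a graph with few short cycles has nearly the same rank under {\em all} twists by phases of a periodic lifting. We may therefore choose the twist, and a matroid union shows that a good one exists. This determines the rank up to a small fraction of $n$. To remove the error we shrink a sparse set of bars to length zero, which frees their directions, and break these degenerate bars at the end.

\head{Contribution and novelty.}
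For every $d\geq2$ and $k\geq2d$, we prove that $k$-regular expanders of large girth are rigid and globally rigid in $\R^d$ (Theorem~\ref{thm:regular}). The expansion constant may be any fixed positive number. The same conclusion holds for all sufficiently large $k$-regular Ramanujan graphs, with no assumption on girth or symmetry (Corollary~\ref{cor:ramanujan}). The bound $2d$ is optimal. For graphs which need not be regular, we obtain a Maxwell-Laman theorem under hypotheses of girth and expansion (Theorem~\ref{thm:laman}).

\head{Related work.}
The closest result is due to Peled \cite{peled}, who proved that $k$-regular graphs with few short cycles have generic rank $(\min\{k/2,d\}+o(1))n$. This leaves $o(n)$ possible degrees of freedom. Sufficient conditions for expanders and pseudorandom graphs are studied by Krivelevich, Lew and Michaeli in \cite{klm-expanders}. For random regular graphs, rigidity was proved for $d=2$, $k\geq4$ in \cite{jss} and for $k\geq501d$ in \cite{klm}, where the bound $2d$ is recorded as a conjecture. Such graphs satisfy the hypotheses of Theorem~\ref{thm:regular} with high probability, but our statements and proofs are deterministic.

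Several tools are borrowed. Bars of length zero with assigned directions were used by Whiteley \cite{whiteley} and Tay \cite{tay}. The relation between stresses and motions in Lemma~\ref{lem:stress}(i) goes back to Connelly \cite{connelly}. Lemma~\ref{lem:vertex} is the classical $1$-extension argument, used in a similar way in \cite{villanyi}. In Section~\ref{sec:rank}, scaling a matrix in order to bound its rank follows \cite{bdwy}, and bounding the number of small eigenvalues by a determinant follows L\"uck \cite{luck}. Twisted ranks on covers of large girth were studied by Friedman \cite{friedman}.

\head{Overview.}
Section~\ref{sec:frameworks} introduces frameworks with bars of length zero. Section~\ref{sec:rank} proves the approximate rank formula, and Section~\ref{sec:main} turns it into an exact rigidity criterion. The applications are in Sections~\ref{sec:regular} and~\ref{sec:minimal}. We end with an algorithmic consequence and open questions.

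\section{Graphs and pinched frameworks}
\label{sec:frameworks}

We fix $d\geq2$ and put $D=\binom{d+1}{2}$. Graphs are finite and simple unless stated otherwise.

\head{Counts.}
Let $G=(V,E)$ have $n$ vertices. For $Y\subseteq V$, we write $i(Y)$, $m(Y)$ and $\partial(Y)$ for the numbers of edges with both ends, at least one end, and exactly one end in $Y$. Put $\|Y\|=\min\{|Y|,n-|Y|\}$. The graph is an {\bf $h$-expander} if $\partial(Y)\geq h\|Y\|$ for all $Y$. We write $N(v)$ for the set of neighbors of $v$, and $N[v]=N(v)\cup\{v\}$. The {\em $L$-ball} of a vertex or an edge is the set of vertices at distance at most $L$ from it.

A graph is {\bf $g$-thin} if at most a fraction $1/g$ of its vertices lie on cycles of length at most $g$. A graph of girth greater than $g$ is $g$-thin. A $g$-thin graph containing a cycle has at least $g$ vertices.

A nonempty set $U\subseteq V$ is {\bf loose} if each of its vertices has fewer than $d$ neighbors outside $U$. The set $V$ is loose, and so is every connected component of a loose set.

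\head{The rigidity matrix.}
Let $F\subseteq E$ be an induced matching, none of whose edges lies in a triangle. The {\bf pinched framework} $(G,F)$ has a point $p_v\in\R^d$ for each vertex, with $p_u=p_v$ for $uv\in F$, and a vector $q_e\in\R^d$ for each $e\in F$. Apart from these identifications, all coordinates are algebraically independent over $\mathbb{Q}$. A {\em motion} is a solution $\xi\in(\R^d)^V$ of
\begin{equation}\label{eq:rows}
\langle p_u-p_v,\xi_u-\xi_v\rangle=0\quad(uv\in E\setminus F),
\qquad
\langle q_{uv},\xi_u-\xi_v\rangle=0\quad(uv\in F).
\end{equation}
The matrix of this system is the {\em rigidity matrix}. The motions $\xi_v=Sp_v+t$, with $S$ skew-symmetric, are {\em trivial}. A graph on $n>d$ vertices is {\bf rigid} if $(G,\emptyset)$ has only trivial motions, or equivalently has rank $dn-D$. It is {\em minimally rigid} if, in addition, $|E|=dn-D$. It is {\em globally rigid} if the edge lengths of a generic placement determine it up to congruence.

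A nonzero trivial motion vanishes at no more than $d-1$ distinct points of the framework. Distinct neighbors of a vertex have distinct positions, so the rigidity matrix has the following property.

\medskip
\noindent
$(*)$ {\em In the block of $d$ columns of any vertex, any $d$ or fewer of the rows at that vertex are linearly independent.}

\medskip
A {\em circuit} is a minimal dependent set of rows, viewed as a subgraph without isolated vertices. Its {\em stress} $\omega$ is the linear dependence among these rows, and has no zero entry. By $(*)$, a circuit has minimum degree greater than $d$.

\head{Breaking the pinched bars.}
As in the loop breaking of \cite{bst}, a degenerate row is a limit of rescaled ordinary rows.

\begin{lemma}\label{lem:break}
The rank of $(G,\emptyset)$ is at least the rank of $(G,F)$.
\end{lemma}

\begin{proof}
For each $e\in F$, move one end by $sq_e$ and divide the ordinary row of $e$ by $s$. As $s\to0$, the resulting matrix tends to that of \eqref{eq:rows}. Its rank is thus at least that of $(G,F)$ for small $s\neq0$, and a generic placement has maximal rank.
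\end{proof}

\begin{lemma}\label{lem:stress}
Let $C$ be a circuit of $(G,F)$ with stress $\omega$, and let $\xi$ be a motion of $C$.

(i) If $v$ is not on an edge of $F$, then $\sum_{vy\in C}\omega_{vy}(\xi_v-\xi_y)=0$.

(ii) If $uv\in F\cap C$, then $\xi_u=\xi_v$.
\end{lemma}

\begin{proof}
Let $R$ consist of the rows of $C$. We may take $\omega$ to be a rational function of the parameters, and then $\omega^tR=0$ identically. Differentiate in any parameter and multiply by $\xi$. Since $R\xi=0$, we obtain $\omega^tR'\xi=0$. The coordinates of $p_v$ give (i). Those of $q_{uv}$ give $\omega_{uv}(\xi_u-\xi_v)=0$.
\end{proof}

\begin{lemma}\label{lem:vertex}
Let $v$ be a vertex and $T$ a set of more than $d$ other vertices, none of these on $F$. Consider a system formed from rows of \eqref{eq:rows} and equations $\xi_x=0$, none involving $v$. Suppose that every solution extends to a velocity at $v$ which respects bars from $v$ to all of $T$. Then every solution is trivial on $T$.
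\end{lemma}

\begin{proof}
The bars at $v$ raise the rank by exactly $d$. Since $p_v$ is generic, they raise it by at most $d$ for any other position of $v$. Given distinct $y,y'\in T$, place $v$ at their midpoint. The bars to $y$ and to $d-1$ vertices of $T\setminus\{y,y'\}$ have independent directions. They already raise the rank by $d$, so every solution still extends. The collinear bars $vy$ and $vy'$ now give $\langle p_y-p_{y'},\xi_y-\xi_{y'}\rangle=0$. This holds for all pairs in $T$, and complete graphs are rigid.
\end{proof}

\section{Rank and periodic liftings}
\label{sec:rank}

The result of this section uses only property $(*)$, and no genericity.

A {\bf $d$-system} on a graph is a real matrix with a block of $d$ columns for each vertex, satisfying $(*)$. It has one row for each edge, supported on the blocks of the two ends. It may also have {\em loops}, which are rows supported on a single block. The degree of a vertex is the number of rows at it. For example, setting $\xi=0$ on a set $X$ in \eqref{eq:rows}, and discarding the zero rows, gives a $d$-system on $G-X$. The edges to $X$ become loops.

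A set of rows is {\bf assignable} if each row can be given to one of its vertices so that no vertex receives more than $d$. By Hall's theorem, this means that every set $Z$ of vertices supports at most $d|Z|$ of the rows. This is sparsity of type $dn$ in the terminology of \cite{bst}.

\begin{theorem}\label{thm:rank}
For every $\Delta$ there are numbers $\varepsilon_g$, tending to $0$ as $g\to\infty$, with the following property. Consider a $d$-system with $N$ vertices and maximum degree at most $\Delta$, in which $N_g$ vertices lie on cycles of length at most $g$. (Loops do not count as cycles.) Then every assignable set $A$ of rows has rank at least $|A|-\varepsilon_gN-\Delta N_g$.
\end{theorem}

\begin{proof}
Keep only the rows of $A$, and delete those at the $N_g$ exceptional vertices. Add generic loops until every vertex is assigned exactly $d$ rows. We obtain a square matrix $R$ of order $dN$. It is a $d$-system of maximum degree at most $\Delta+d$ on a graph of girth greater than $g$. It suffices to prove $\dim\ker R\leq\varepsilon_gN$. Let $I$ be its set of rows.

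\head{Scaling.}
For a set $B$ of $d$ rows at $v$, let $[B]_v>0$ be the absolute value of their determinant in the block of $v$. For $t\in\R^I$ put
\[
\Phi(t)=\sum_v\max_B\Big(\log[B]_v+\sum_{e\in B}t_e\Big)-\sum_{e\in I}t_e .
\]
This function is convex and piecewise linear. Evaluating each maximum at the rows assigned to $v$ shows that it is bounded below. Hence it attains its minimum. After multiplying the rows by positive numbers, we may assume that this happens at $t=0$.

Call $B$ {\em maximal at $v$} if it maximizes $[B]_v$. Change basis in each block so that one maximal set becomes the identity matrix. The maximal sets are then those with $[B]_v=1$. By Cramer's rule, all entries of $R$ lie in $[-1,1]$. For $J\subseteq I$, the derivative of $\Phi$ at $0$ in the direction of the indicator vector of $J$ is nonnegative. Thus
\begin{equation}\label{eq:union}
|J|\leq\sum_v\max\{|B\cap J| : B\text{ maximal at }v\}.
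\end{equation}

\head{Matroid union.}
There is a constant $c\in(0,1]$, depending only on $d$ and $\Delta$, with the following property. Every family of at most $\Delta+d$ vectors in $[-1,1]^d$ which contains the standard basis carries a matroid of rank $d$ such that
\[
|\det B|\geq1\ \Longrightarrow\ B\text{ is a basis}\ \Longrightarrow\ |\det B|\geq c .
\]
Indeed, otherwise take a convergent sequence of counterexamples with $c\to0$. The linear matroid of the limit has both properties for all late terms, a contradiction.

Choose such a matroid on the rows at each vertex $v$, with rank function $r_v$, and give the other rows rank zero. By \eqref{eq:union}, we have $|J|\leq\sum_vr_v(J)$ for all $J\subseteq I$. This is the condition of the matroid union theorem \cite{oxley} for a partition of $I$ into sets $B_v$, each independent in the matroid at $v$. Since $|I|=dN$, each $B_v$ is a basis, so $[B_v]_v\geq c$.

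\head{Loop breaking.}
Write $R=R'+R''$, where $R'$ retains, in each row of $B_v$, only the block of $v$. Thus $R'$ consists entirely of loops, and $|\det R'|\geq c^N$. Break all these loops at once by putting
\[
R_\theta=R'+\theta R'' .
\]
For $|\theta|=1$, this is the matrix at phase $\theta$ of the $\mathbb{Z}$-periodic lifting in which every edge of $B_v$ leads from $v$ to the next cell. By the maximum principle for the polynomial $\det R_\theta$, there is a complex $\theta$ with
\begin{equation}\label{eq:det}
|\theta|=1\qquad\text{and}\qquad|\det R_\theta|\geq c^N .
\end{equation}

\head{Removing the phase.}
The trace of $(R_\theta^*R_\theta)^j$ is a sum over closed walks with $j$ steps, pauses being allowed. Crossing an edge contributes a factor $\theta$ in one direction and $\bar\theta$ in the other. For $j\leq g$, the edges of such a walk form a tree, and each is crossed equally often in both directions. Hence
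\[
\tr f(R^*R)=\tr f(R_\theta^*R_\theta)\qquad\text{for every polynomial $f$ of degree at most $g$.}
\]
The absolute row sums of $R$ and $R_\theta$ are at most $2d$, and the absolute column sums at most $\Delta+d$. The eigenvalues of both products therefore lie in $[0,\beta]$, where $\beta=2d(\Delta+d)$.

Let $\lambda_1,\dots,\lambda_{dN}\in(0,1]$ be the eigenvalues of $R_\theta^*R_\theta/\beta$. By \eqref{eq:det}, we have $\sum_i\log(1/\lambda_i)\leq KN$, where $K=\log(\beta^d/c^2)$. So at most $2KN/\log g$ of them are smaller than $g^{-1/2}$. Taking $f(x)=(1-x/\beta)^g$ gives
\[
\dim\ker R\leq\tr f(R^*R)=\sum_i(1-\lambda_i)^g\leq\Big(\frac{2K}{\log g}+de^{-\sqrt g}\Big)N .\qedhere
\]
\end{proof}

\section{A rigidity criterion for expanders}
\label{sec:main}

This section contains the main theoretical result. Its case (c2) allows Maxwell's count to hold with equality.

\begin{theorem}\label{thm:main}
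For all $\Delta$, $h>0$ and $b\geq D$ there is $g$ such that the following holds. A graph $G$ with $n\geq g$ vertices and maximum degree at most $\Delta$ is rigid in $\R^d$ if it satisfies (a), (b), and one of (c1), (c2):

\medskip
(a) $\partial(Y)\geq h\|Y\|-b$ for all $Y\subseteq V$;

\medskip
(b) every loose set induces a $g$-thin graph, and no loose set of size at most $n/2$ induces a tree;

\medskip
(c1) $m(Y)\geq(d+h)|Y|-b$ for all $Y\subseteq V$;

\medskip
(c2) $|E|\geq dn-D$, \ $i(Y)\leq d|Y|-h\|Y\|$ for all $Y\subseteq V$, and every subgraph of minimum degree greater than $d$ is $g$-thin.
\end{theorem}

Applying the inequality of (c2) to $Y$ and to its complement gives
\begin{equation}\label{eq:complement}
m(Y)\geq d|Y|+h\|Y\|-D,\qquad\partial(Y)\geq2h\|Y\|-D .
\end{equation}
In particular, (c2) implies (a).

We need two lemmas. Throughout this section, constants are independent of $g$, and $o(1)$ refers to $g\to\infty$, uniformly over the graphs considered. Two facts will be used repeatedly, for fixed $L$ and bounded degree. In a $g$-thin graph on $N$ vertices, all but $o(N)$ vertices and edges have an $L$-ball which induces a tree. From any set of vertices or edges, one can greedily select a constant fraction with pairwise disjoint $L$-balls.

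\head{Circuits.}
Theorem~\ref{thm:rank} cannot detect a single dependence. However, by Lemma~\ref{lem:stress}(i), a single dependence imposes a condition at each vertex off $F$, and these conditions can be detected.

\begin{lemma}\label{lem:circuit}
For all $\Delta$ and $c>0$, the following holds for large $g$. No $g$-thin circuit $C$ of a pinched framework of maximum degree at most $\Delta$ satisfies $i_C(Y)\leq(d-c)|Y|$ for all $Y$.
\end{lemma}

\begin{proof}
Suppose $C$ is such a circuit, with $N$ vertices. All counts and distances in this proof refer to $C$. Fix $L\geq2$ with $\Delta^2/(L-1)\leq c$. Since $F$ is an induced matching, every vertex on $F$ has a neighbor off $F$. So at least $N/(\Delta+1)$ vertices are off $F$. Among them choose a set $S$ of at least $\sigma N$ vertices whose $L$-balls are disjoint and induce trees, where $\sigma>0$ is a constant. Let $X=\bigcup_{v\in S}N[v]$, and let $a$ be the number of edges not inside $X$.

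We claim that these $a$ rows are assignable in the $d$-system on $C-X$. It suffices to check that a connected set $Z$ of vertices outside $X$ supports at most $d|Z|$ of them. If $Z$ lies in one of the balls, it spans $|Z|-1$ edges and sends at most one edge to $X$. Otherwise, $Z$ has at least $L-1$ vertices in the ball of each $v\in S$ for which it is adjacent to $N[v]$. It then sends at most $\Delta^2|Z|/(L-1)\leq c|Z|$ edges to $X$, and spans at most $(d-c)|Z|$. This proves the claim.

Let $\mu(X)$ be the dimension of the space of motions of $C$ vanishing on $X$. By Theorem~\ref{thm:rank},
\[
\mu(X)\leq d(N-|X|)-a+o(N).
\]
Obtain $X'$ from $X$ by removing one neighbor of each $v\in S$. This adds $d|S|$ unknowns and $|S|$ equations, so
\[
\mu(X')\geq d(N-|X|)-a+(d-1)|S| .
\]
By Lemma~\ref{lem:stress}(i), a motion vanishing on $X'$ vanishes on $X$. Hence $\mu(X')=\mu(X)$, which gives the contradiction $(d-1)\sigma N\leq o(N)$.
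\end{proof}

\head{Firm edges.}
Fix a pinched framework $(G,F)$ and a set $U\subseteq V$. An edge $uv$ of $G[U]$ is {\em close to $F$} if $N[u]\cup N[v]$ contains a vertex on $F$. It is {\bf firm} if it is not close to $F$, both ends have degree greater than $d$, and every motion vanishing outside $U$ is trivial on $N[u]\cup N[v]$. Here degrees and neighborhoods are taken in $G$.

\begin{lemma}\label{lem:firm}
Fix $\Delta$, $b$ and $c>0$. Suppose that $G$ has maximum degree at most $\Delta$, that $G[U]$ is $g$-thin with $|U|\geq g$, and that $m(Z)\geq(d+c)|Z|-b$ for all $Z\subseteq U$. Then all but $o(|U|)$ edges of $G[U]$ are firm or close to $F$.
\end{lemma}

\begin{proof}
Let $V_0\subseteq U$ be a maximal set, possibly empty, with $m(V_0)\leq(d+c/2)|V_0|$. Then $|V_0|\leq2b/c$. Since $m$ is subadditive,
\begin{equation}\label{eq:surplus}
m(Z)>(d+c/2)|Z|\qquad\text{for every nonempty }Z\subseteq U\setminus V_0 .
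\end{equation}
In particular, the vertices of $U\setminus V_0$ have degree greater than $d$.

Suppose that $\varepsilon|U|$ edges are neither firm nor close to $F$, where $\varepsilon>0$ is fixed and $g$ is large. Fix an integer $L\geq4\Delta/c$. Among these edges choose a set $S$ of at least $\sigma|U|$ which avoid $V_0$, and whose $L$-balls in $G[U]$ are disjoint and induce trees. Here $\sigma>0$ is a constant. Let $W$ be the set of their ends.

Consider a connected set $Z\subseteq U\setminus(V_0\cup W)$. If it lies in one of the balls, it sends at most one edge to $W$. Otherwise it has at least $L$ vertices in the ball of each edge of $S$ to which it is adjacent, and sends at most $2\Delta|Z|/L\leq c|Z|/2$ edges to $W$. In both cases, \eqref{eq:surplus} shows that $Z$ meets at least $d|Z|$ edges of $G-W$. Summing over components extends this to all $Z$.

By Hall's theorem, every vertex of $U\setminus(V_0\cup W)$ can be assigned $d$ edges of $G-W$ of its own. Apply Theorem~\ref{thm:rank} to the $d$-system on these vertices. Allowing $d|V_0|$ further dimensions for $V_0$, we find that the motions of $G-W$ vanishing outside $U$ form a space of dimension $o(|U|)$. For the rest of this proof, all motions vanish outside $U$.

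Now restore the pairs $uv\in S$ one at a time, first $u$ and then $v$. Each restored vertex brings at least $d$ bars to vertices already present, so the dimension of the motion space never increases. Since $|S|$ exceeds the initial dimension, there is a pair for which neither step lowers it. Let $G_0$ be the graph just before this pair is restored, and $G_1$ the graph after restoring $u$. Every motion of $G_0$ extends to $u$, and every motion of $G_1$ extends to $v$.

By Lemma~\ref{lem:vertex}, the motions of $G_1$ are trivial on $N(v)$. Put $T=(N(u)\cup N(v))\setminus\{u,v\}$. If $T\subseteq N(v)$, they are trivial on $T$. Otherwise $|T|>d$. Adding bars from $u$ to $N(v)\setminus\{u\}$ does not change the motions of $G_1$, so Lemma~\ref{lem:vertex} applies to $u$ and $T$, with the same conclusion. Both $u$ and $v$ have at least $d$ neighbors in $T$, and thus follow the same trivial motion. So $uv$ is firm, a contradiction.
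\end{proof}

Two trivial motions which agree at $d$ distinct points of the framework are equal. Hence, if $U'$ has at least two vertices and is connected by firm edges, each motion vanishing outside $U$ agrees with {\em one} trivial motion on $U'$ and all its neighbors.

\medskip
\noindent
{\em Proof of Theorem~\ref{thm:main}:}
Fix an integer $M\geq4\Delta^2(2+b+d\Delta)/h$. In case (c1), put $F=\emptyset$. In case (c2), let $F$ be a maximal set of edges which lie in no triangle and have pairwise disjoint $M$-balls. Since $V$ is loose, $G$ is $g$-thin. Thus in case (c2) we have $|F|\geq\sigma n$ for a constant $\sigma>0$.

Suppose that $G$ is not rigid. By Lemma~\ref{lem:break}, the rank of $(G,F)$ is less than $dn-D$, so $(G,F)$ has a nontrivial motion $\xi$. We reach a contradiction in three steps.

\head{Step 1: creating a surplus.}
We construct a pinched framework $G'$, by contracting edges of $F$, on which $\xi$ is still a motion and which satisfies
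\begin{equation}\label{eq:linear}
m_{G'}(Z)\geq(d+c)|Z|-b\qquad\text{for all }Z,
\end{equation}
with a constant $c>0$. In case (c1), take $G'=G$.

In case (c2), the rows of $(G,F)$ are dependent. Let $C$ be a circuit; it is $g$-thin by hypothesis. We claim that $|E\setminus C|=o(n)$. Suppose instead that $|E\setminus C|\geq\eta n$ for a fixed $\eta\in(0,1)$. Since $|E|=i(V)\leq dn$, we have $|C|\leq(d-\eta)n$. If $n-|Y|\leq\eta n/(2d)$, then
\[
i_C(Y)\leq(d-\eta)n\leq(d-\eta/2)|Y| .
\]
For all other sets, $\|Y\|\geq\eta|Y|/(2d)$, and (c2) gives $i_C(Y)\leq(d-h\eta/(2d))|Y|$. This contradicts Lemma~\ref{lem:circuit} and proves the claim.

Put $F'=F\cap C$, so that $|F\setminus F'|=o(n)$. Let $G'$ arise by contracting $F'$, with the edges of $F\setminus F'$ still pinched. The conditions on $F$ ensure that $G'$ is a pinched framework on a simple graph. It is $\lfloor g/2\rfloor$-thin and has maximum degree at most $2\Delta$. By Lemma~\ref{lem:stress}(ii), $\xi$ defines a motion of $G'$.

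Let $Z$ contain $j$ contracted vertices, and let $\tilde Z\subseteq V$ be its preimage. By \eqref{eq:complement},
\[
m_{G'}(Z)=m_G(\tilde Z)-j\geq d|Z|+(d-1)j+h\|\tilde Z\|-D .
\]
Either $j\geq|F'|/2$ or $n-|\tilde Z|\geq|F'|/2$. As $|F'|\geq\sigma n/2$ for large $g$, we obtain \eqref{eq:linear}.

\head{Step 2: the motion is trivial on a majority of the vertices.}
Apply Lemma~\ref{lem:firm} to $G'$ and its whole vertex set. Only $o(n)$ edges of $G'$ are pinched, so all but $o(n)$ edges are firm. Delete the other edges of $G'$ from $G$. Some remaining component has more than $n/2$ vertices. Otherwise, a union $Y$ of components would have $n/4\leq|Y|\leq n/2$ and $\partial(Y)=o(n)$, contrary to (a).

On this component, $\xi$ agrees with a trivial motion, which we subtract. The support $U=\{v:\xi_v\neq0\}$ now satisfies $0<|U|<n/2$.

\head{Step 3: the support is empty.}
We return to $(G,F)$. By $(*)$, the set $U$ is loose. By (b), the graph $G[U]$ is $g$-thin, and each of its components is $g$-thin and contains a cycle. Each component therefore has at least $g$ vertices. By (c1) or \eqref{eq:complement}, we have $m(Z)\geq(d+h)|Z|-b$ for all $Z\subseteq U$. So Lemma~\ref{lem:firm} applies to $U$.

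If $f\in F$ is within distance $1$ of $U$, its $M$-ball contains at least $M$ vertices of $U$, provided $g\geq M$. There are at most $|U|/M$ such $f$, and each makes at most $2\Delta^2$ edges close to $F$. The number $\nu$ of edges of $G[U]$ which are not firm thus satisfies
\[
\nu\leq2\Delta^2|U|/M+o(|U|).
\]
Delete these edges from $G[U]$, and let $U_1,\dots,U_r$ be the resulting components. Then $r\leq\nu+|U|/g$.

Each $U_i$ has fewer than $d$ neighbors outside $U$. For a single vertex this is looseness. For a larger component, these neighbors are off $F$ and are zeros of one nonzero trivial motion. Summing (a) over the components, we get
\[
h|U|-br\leq\sum_i\partial(U_i)\leq2\nu+d\Delta r .
\]
By the choice of $M$, it follows that
\[
h|U|\leq(2+b+d\Delta)\,\nu+o(|U|)\leq h|U|/2+o(|U|).
\]
This is impossible for large $g$, and Theorem~\ref{thm:main} is proved.\qed

\section{Regular expanders and Ramanujan graphs}
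\label{sec:regular}

In a $k$-regular graph, call a set $Y$ of at least two vertices {\bf dense} if all its vertices, with at most one exception, have at least $k/2+1$ neighbors in $Y$.

\begin{theorem}\label{thm:regular}
For all $d\geq2$, $k\geq2d$ and $h>0$ there is $g$ such that the following holds. Let $G$ be a $k$-regular $h$-expander which has girth greater than $g$ or, more generally, in which every dense set induces a $g$-thin graph. Then $G-w$ is rigid in $\R^d$ for every vertex $w$, and $G$ is rigid and globally rigid in $\R^d$.
\end{theorem}

\begin{proof}
We apply Theorem~\ref{thm:main} to $G-w$, with $b=\max\{k,D\}$, with $\min\{h,1\}/2$ in place of $h$, and with $\lfloor g/2\rfloor$ in place of $g$. The set $V$ is dense and contains a cycle, so $n\geq g$. Condition (a) holds because only $k$ edges have been deleted.

Let $U$ be loose in $G-w$. Each of its vertices has at least $k-d+1\geq k/2+1$ neighbors in $U\cup\{w\}$. This set is therefore dense, and $G[U]$ is $\lfloor g/2\rfloor$-thin. Moreover, $G[U]$ has minimum degree at least $2$ and is not a tree. This gives (b).

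If $k>2d$, then $m_{G-w}(Y)\geq k|Y|/2-k$, which gives (c1). If $k=2d$, then $G-w$ has $d(n-1)-d\geq d(n-1)-D$ edges, and $i(Y)=d|Y|-\partial_G(Y)/2$. A subgraph of minimum degree greater than $d$ has a dense vertex set. This gives (c2).

Thus every $G-w$ is rigid, and so is $G$. By a theorem of Tanigawa \cite{tanigawa}, a graph which remains rigid in $\R^d$ after the deletion of any one vertex is globally rigid in $\R^d$.
\end{proof}

\noindent
{\bf Remark:} Neither hypothesis can be omitted. Exchanging the ends of two edges between two copies of a regular graph of large girth gives a connected regular graph of large girth with a $2$-edge cut, which is flexible. Replacing each vertex of a $(d-1)(d+2)$-regular expander by a copy of $K_{d+2}$ gives a $2d$-regular expander of rank at most $dn-n/(d+2)$.

\begin{corollary}\label{cor:ramanujan}
Let $d\geq2$. If $k\geq2d$, all but finitely many $k$-regular Ramanujan graphs are rigid and globally rigid in $\R^d$. If $k<2d$, only finitely many are rigid in $\R^d$.
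\end{corollary}

\begin{proof}
For $k<2d$ and large $n$ we have $kn/2<dn-D$. Let $k\geq2d$. We use three known properties of $k$-regular Ramanujan graphs.
\begin{itemize}
\item They are $h$-expanders with $h=(k-2\sqrt{k-1})/2$, by the standard spectral bound on cuts.
\item For fixed $g$, the fraction of vertices on cycles of length at most $g$ tends to $0$ as $n\to\infty$ (Ab\'ert, Glasner and Vir\'ag \cite{agv}).
\item For every $a>1+\sqrt{k-1}$ there is $\alpha=\alpha(k,a)>0$ such that every set inducing average degree at least $a$ has at least $\alpha n$ vertices (Kahale \cite{kahale}).
\end{itemize}
It suffices to show that dense sets have size at least $\alpha n$ for some fixed $\alpha>0$. They then induce $g$-thin graphs for large $n$, and Theorem~\ref{thm:regular} applies.

Put $\delta=\lceil k/2\rceil+1\geq3$ and $a=(\delta^2+2)/(\delta+1)$. Write a dense set as a disjoint union $Y=U\cup\{w\}$, where each vertex of $U$ has at least $\delta$ neighbors in $Y$. Then $|U|\geq\delta$. If $w$ has at least two neighbors in $U$, the average degree of $G[Y]$ is at least $(\delta|U|+2)/(|U|+1)\geq a$. Otherwise $|U|\geq\delta+1$, and the average degree of $G[U]$ is at least $\delta-1/(\delta+1)\geq a$.

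Finally, $a>1+\sqrt{2\delta-3}\geq1+\sqrt{k-1}$. For $\delta=3$ the first inequality reads $11/4>1+\sqrt3$, and for $\delta=4$ it reads $18/5>1+\sqrt5$. For $\delta\geq5$ it follows from $a>\delta-1$. Kahale's theorem completes the proof.
\end{proof}

\section{Minimal rigidity and covering graphs}
\label{sec:minimal}

For graphs which are not regular, the appropriate form of expansion is the inequality in (c2). For $2d$-regular graphs it says precisely that the graph is a $2h$-expander.

\begin{theorem}\label{thm:laman}
For all $d\geq2$, $\Delta$ and $h>0$ there is $g$ such that the following holds. Let $G$ have $n>d$ vertices, $dn-D$ edges, maximum degree at most $\Delta$ and girth greater than $g$. Suppose that $i(Y)\leq d|Y|-h\|Y\|$ for all $Y$. Then the following are equivalent:

\medskip
(i) $G$ is minimally rigid in $\R^d$;

\medskip
(ii) $i(Y)\leq d|Y|-D$ for every set $Y$ of at least $d$ vertices;

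\medskip
(iii) no loose set of fewer than $D/h$ vertices induces a tree.
\end{theorem}

\begin{proof}
Since $dn-D\geq n$, the graph has a cycle, and $n>g$. The implication from (i) to (ii) is Maxwell's condition.

A loose set $U$ which induces a tree satisfies
\[
m(U)\leq(|U|-1)+(d-1)|U|<d|U| .
\]
If $|U|<D/h$ and $g$ is large, its complement violates (ii). So (ii) implies (iii).

If such a set has $|U|\leq n/2$, then \eqref{eq:complement} gives $|U|<D/h$. Hence (iii) and the girth assumption imply condition (b) of Theorem~\ref{thm:main}. Conditions (c2) and (a) hold as well, and (i) follows.
\end{proof}

We also obtain a finite counterpart of the periodic theorem in \cite{bst}, in which a count on a quotient graph gives the rigidity of its covers.

\begin{corollary}
Let $H$ be a multigraph with $d|V(H)|$ edges, in which every proper nonempty vertex set $X$ spans fewer than $d|X|$ edges. For every $h>0$ there is $g$ such that every finite cover of $H$ which is an $h$-expander of girth greater than $g$ is rigid in $\R^d$.
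\end{corollary}

\begin{proof}
Let a set $Y$ in the cover have $y_x$ vertices above $x\in V(H)$, and put $s=\max_xy_x-\min_xy_x$. At most $\min\{y_x,y_{x'}\}$ edges above an edge $xx'$ lie inside $Y$. Summing the hypothesis over the sets $\{x:y_x\geq t\}$, $t=1,2,\dots$, gives $d|Y|-i(Y)\geq s$.

Put $K=\sum_x|\deg x-2d|$. Since $\sum_x(\deg x-2d)=0$, we have
\[
\partial(Y)=2\big(d|Y|-i(Y)\big)+\sum_x(\deg x-2d)\,y_x\leq(K+2)\big(d|Y|-i(Y)\big).
\]
Thus (c2) holds with $h/(K+2)$ in place of $h$. The cover has $dn$ edges, so $m(U)\geq d|U|$ for all $U$, and no loose set induces a tree. Theorem~\ref{thm:main} applies.
\end{proof}

\section{Algorithms}

Fix $d$, $\Delta$ and $h$. For graphs known to satisfy the hypotheses of Theorem~\ref{thm:laman}, rigidity in $\R^d$ can be decided deterministically in $O(n)$ time. Each vertex belongs to a bounded number of connected sets of size less than $D/h$, and condition (iii) is checked by listing them. When the test fails, it returns a tree whose vertices can move while all other vertices stay fixed.

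\subsection*{Conclusions}

Periodic liftings, matroid union and loop breaking give the rank of a framework with few short cycles up to a small error. On expanders, pinching a sparse set of bars removes the error. As a result, degree $2d$ is the exact threshold for the rigidity and global rigidity of large Ramanujan graphs in $\R^d$.

Three questions remain open: (a) to find good bounds on the girth in Theorem~\ref{thm:regular} and on the size of the exceptions in Corollary~\ref{cor:ramanujan}; (b) to decide whether large cyclic edge-connectivity can replace expansion; and (c) to prove analogous statements for low-rank matrix completion.

\end{document}
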